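\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\usepackage[margin=2cm]{geometry}
\setlist{topsep=3pt,itemsep=1pt,parsep=0pt}

\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}{Corollary}
\newtheorem{Conjecture}{Conjecture}
\newtheorem{Lemma}{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\os}{o^{*}}
\DeclareMathOperator{\PM}{pm}
\DeclareMathOperator*{\avg}{avg}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title{Parallel classes in designs and the remaining case\\ of the generalized Nov\'{a}k conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Feng, Horsley and Wang conjectured that every large cyclic $(v,k,\lambda)$-design with $\lambda\leq k-1$ has pairwise disjoint base blocks. This is known for $\lambda\leq k-2$. The case $\lambda=k-1$ asks for a perfect matching in a sparse hypergraph, as does the problem of finding a parallel class in a Steiner system. We prove a general theorem of this kind for every edge size: a large almost regular $k$-uniform hypergraph with $n\equiv0\pmod k$ vertices, degree $D$ and codegrees $O(D/n)$ has a perfect matching unless it is polynomially close to having an additive structure. We deduce that the base blocks of a large cyclic $(v,k,k-1)$-difference family have disjoint translates unless all but $v^{1-c}$ of them vanish at a common root of unity in a finite field. Projective spaces show that an exception is needed, so the conjecture as stated is false. We also deduce that, for all $k>t\geq2$, almost every Steiner system $S(t,k,v)$ has $\lfloor v/k\rfloor$ disjoint blocks, and that when $k<2t$ every $t$-design has a partial parallel class missing a bounded number of points.
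\end{abstract}

\section{Introduction}

A {\em $t$-$(v,k,\lambda)$ design} consists of a set $V$ of $v$ {\em points} and a multiset $\B$ of $k$-subsets of $V$, its {\em blocks}, such that any $t$ points lie together in exactly $\lambda\geq1$ blocks. We speak of a {\em $(v,k,\lambda)$-design} when $t=2$ and of a {\em Steiner system} $S(t,k,v)$ when $\lambda=1$. A set of disjoint blocks is a {\em partial parallel class}, and it is a {\em parallel class} if it covers $V$.

A design on $\Z_v$ is {\em cyclic} if translation preserves $\B$. The blocks then fall into orbits, which we count with multiplicity, and an orbit with fewer than $v$ blocks is {\em short}. If a cyclic $(v,k,\lambda)$-design has no short orbits, then a set of orbit representatives, or {\em base blocks}, covers each nonzero element of $\Z_v$ exactly $\lambda$ times as a difference. Such a family is a {\em cyclic difference family}, written $(v,k,\lambda)$-CDF.

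Nov\'{a}k \cite{Novak} conjectured that the base blocks of any $(v,3,1)$-CDF can be translated so as to become disjoint. Feng, Horsley and Wang \cite{FHW} proved this for large $v$ and proposed the following generalization.

\begin{Conjecture}\textup{\cite[Conjecture 3]{FHW}}\label{conj}
If $\lambda\leq k-1$ and $v$ is large in terms of $k$, then the block orbits of every cyclic $(v,k,\lambda)$-design have pairwise disjoint representatives.
\end{Conjecture}

They settled the range $\lambda\leq(k-1)/2$ using the theorem of Pippenger and Spencer \cite{PS}, and Ming, Feng and Zhang \cite{MFZ} extended it to $\lambda\leq k-2$. In these cases a positive proportion of the points is left unused. When $\lambda=k-1$ there is no such room. The design has $v(v-1)/k$ blocks, so if $k\geq3$ and some orbit is short, there are at least $\frac{v-1}{k}+\frac12>\frac vk$ orbits and the conclusion is impossible. The real question therefore concerns $(v,k,k-1)$-CDFs, where disjoint translates must cover all points but one. Here there is an algebraic obstruction. We say that $B\subseteq\Z_v$ {\em vanishes} at a $v$th root of unity $\omega$ in some field if $\sum_{b\in B}\omega^b=0$.

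\begin{Lemma}\label{L:obstruction}
If all base blocks of a $(v,k,k-1)$-CDF vanish at the same $v$th root of unity $\omega\neq1$, then they do not have pairwise disjoint translates. Whenever $k-1$ is a prime power, there are such families for infinitely many $v$.
\end{Lemma}

\begin{proof}
Disjoint translates would miss a single point $x$, giving $0=\sum_{y\in\Z_v}\omega^y=\omega^x$.

Now let $k=q+1$ for a prime power $q$, let $s\geq3$ be odd and let $v=(q^s-1)/(q-1)$. The powers of a primitive element $g$ of $\mathbb{F}_{q^s}$ identify the points of $\mathrm{PG}(s-1,q)$ with $\Z_v$, and the lines form a cyclic $(v,k,1)$-design. No orbit is short, as $v\equiv1\pmod k$. So $q$ copies of each base block form a $(v,k,k-1)$-CDF. Every line vanishes at $\omega=g^{q-1}$, because $\sum_{a,b\in\mathbb{F}_q}(ax+by)^{q-1}=0$ for all $x,y\in\mathbb{F}_{q^s}$.
\end{proof}

That these spaces have no set of disjoint lines missing just one point is classical \cite{Beu}. Thus Conjecture~\ref{conj} fails for $\lambda=k-1$ even without short orbits. Our first theorem shows that every large counterexample without short orbits is very close to having this obstruction.

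\begin{Theorem}\label{T:cyclic}
For each $k\geq2$ there are $c>0$ and $v_0$ such that every $(v,k,k-1)$-CDF with $v\geq v_0$ has one of the following properties.
\begin{itemize}
\item[\textup{(i)}] Its base blocks have pairwise disjoint translates.
\item[\textup{(ii)}] There is a $v$th root of unity $\omega\neq1$ in a finite field at which all but at most $v^{1-c}$ of its base blocks vanish.
\end{itemize}
\end{Theorem}

The difficulty in Theorem~\ref{T:cyclic} is shared by a much older problem, that of finding a parallel class in a given design. For triple systems a good deal is known. Montgomery \cite{Mon} proved that every large $S(2,3,v)$ has a partial parallel class missing at most four points. Kwan \cite{Kwan} proved that almost every $S(2,3,v)$ with $3\mid v$ has a parallel class, while Bryant and Horsley \cite{BryHor} constructed infinitely many that do not. For $k\geq4$ the general results are much weaker. Alon, Kim and Spencer \cite{AKS} showed that every $S(2,k,v)$ has a partial parallel class missing $O(v^{1-1/(k-1)})$ points, and Kang, K\"{u}hn, Methuku and Osthus \cite{KKMO} lowered the exponent by a small constant (see also \cite{GK}).

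There is a reason for this contrast. The proofs in \cite{Kwan,Mon} use absorption, which relies on small sets of points that can be partitioned into blocks in two ways. In a random-like $S(2,k,v)$ one expects only about $v^{(4-k)j}$ such configurations with $j$ blocks on each side, and so none of bounded size once $k\geq5$.

Our main result finds perfect matchings without using such configurations. Hypergraphs may have repeated edges. The {\em codegree} of two distinct vertices is the number of edges containing both. For $D>0$, we call a $k$-uniform hypergraph $G=(V,E)$ on $n$ vertices {\em $(D,\gamma,C)$-regular} if $n\geq1/\gamma$, all degrees lie between $(1-\gamma)D$ and $(1+\gamma)D$, and all codegrees are at most $CD/n$. When $k\mid n$, a partition of $V$ is {\em balanced} if every edge has exactly $k|V_i|/n$ vertices in each part $V_i$. The partition with one part is always balanced.

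A {\em labelling} is a map $\phi:V\to\R/\Z$. For a set or list $S$ of vertices we put $\phi(S)=\sum_{x\in S}\phi(x)$. We write $\|\cdot\|$ for the distance to the nearest integer and $\avg$ for an average over a finite set. Borrowing a term from \cite{CFP}, we call $\phi$ {\em $\epsilon$-additive} if $\avg_{e\in E}\|\phi(e)\|\leq\epsilon$. A $0$-additive labelling with $\phi(V)\neq0$ clearly rules out a perfect matching.

\begin{Theorem}\label{T:main}
For all $C\geq k\geq2$ there are $c,\gamma_0>0$ with the following property. Let $\gamma\leq\gamma_0$, and let $G$ be a $(D,\gamma,C)$-regular $k$-uniform hypergraph on $n\equiv0\pmod k$ vertices with a balanced partition. Then one of the following holds.
\begin{itemize}
\item[\textup{(i)}] $G$ has at least $\bigl((1-\gamma^c)D\ee^{1-k}\bigr)^{n/k}$ perfect matchings.
\item[\textup{(ii)}] $G$ has a $\gamma^c$-additive labelling $\phi$ such that $\avg_x\|\phi(x)-a(x)\|\geq\frac1{30kC}$ for every labelling $a$ that is constant on each part.
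\end{itemize}
\end{Theorem}

The count in (i) is best possible up to the error term, by Lemma~\ref{L:upper} below. Theorem~\ref{T:main} may be viewed as a sparse counterpart of the theory of divisibility barriers that Keevash and Mycroft \cite{KM} developed for dense hypergraphs. It applies, for instance, to common transversals of $k-2$ mutually orthogonal Latin squares. For a single Latin square, Eberhard, Manners and Mrazovi\'{c} \cite{EMM} obtained a more precise count under a quasirandomness hypothesis, also without absorption. For designs we obtain the following, in which $\lambda$ is unrestricted.

\begin{Corollary}\label{C:designs}
For each $k\geq2$ there are $c>0$ and $v_0$ such that every $(v,k,\lambda)$-design with $v\geq v_0$ has $\lfloor v/k\rfloor$ pairwise disjoint blocks, unless it has a $v^{-c}$-additive labelling $\phi$ with $\avg_x\|\phi(x)-a\|\geq\frac{1}{40k^2}$ for all $a\in\R/\Z$.
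\end{Corollary}

\begin{proof}
Delete fewer than $k$ points, and the blocks through them, to leave a multiple of $k$ points. The result is $(D,2k^2/v,k)$-regular with $D=\lambda(v-1)/(k-1)$. Apply Theorem~\ref{T:main} with one part. In case (ii), label the deleted points $0$ and decrease $c$.
\end{proof}

Such labellings are rare, and this extends Kwan's theorem to all Steiner systems. We know of no earlier proof of the existence statement below for $t=2$ and any $k\geq4$.

\begin{Theorem}\label{T:random}
Fix $k>t\geq2$, and let $v\to\infty$ through orders for which an $S(t,k,v)$ exists. All but an $\exp(-\Omega(v^t))$ proportion of the Steiner systems $S(t,k,v)$ on a given point set have $\lfloor v/k\rfloor$ pairwise disjoint blocks. In fact they have $((1+o(1))r\ee^{1-k})^{v/k}$ such sets of blocks, where $r$ is the number of blocks through a point.
\end{Theorem}

The method also gives a result with no exceptional case.

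\begin{Theorem}\label{T:bounded}
Let $2\leq t<k<2t$. There is a constant $\ell=\ell(t,k)$ such that every $t$-$(v,k,\lambda)$ design has a partial parallel class missing at most $\ell$ points.
\end{Theorem}

This covers all Steiner quadruple systems, for example. For Steiner triple systems it gives a short proof of Montgomery's theorem with a larger constant.

\section{Preliminaries}

We write $\PM(G)$ for the number of perfect matchings of $G$, which is $1$ if $G$ has no vertices. The hypergraph induced on $U$ is $G[U]$, and $G-L=G[V\setminus L]$. A set $S$ is {\em split} by a perfect matching $M$ if no edge of $M$ contains two vertices of $S$. We put $a^+=\max(a,0)$.

When discussing $(D,\gamma,C)$-regular $k$-uniform hypergraphs, we regard $k$ and $C$ as fixed and $\gamma$ as sufficiently small. Constants in $O(\cdot)$ depend only on the fixed parameters. We write $\os(X)$ for a quantity that is $O(\gamma^cX)$ for some $c>0$ depending only on the fixed parameters. In particular $1/n=\os(1)$. If this notation occurs in a hypothesis, then the constants in the conclusion may depend on those in the hypothesis.

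We need two standard counting estimates, and we include proofs of the forms that we use. The first is a weighted version of a bound of Luria \cite{Luria}, based on the entropy method of Radhakrishnan \cite{Rad}. Given positive edge weights $w$, let $\PM_w(G)$ be the sum of $\prod_{e\in M}w(e)$ over all perfect matchings $M$.

\begin{Lemma}\label{L:upper}
Let $G$ be a $k$-uniform hypergraph on $km$ vertices with positive edge weights of total $dm$. Suppose that the edges containing any two given vertices have total weight at most $\Delta$. Then $\log\PM_w(G)\leq m\Phi_\Delta(d)$, where
\[\Phi_\Delta(d)=\int_0^1\log(du^{k-1}+k^2\Delta)\,\mathrm{d}u.\]
The function $\Phi_\Delta$ is increasing and concave, and $\Phi_\Delta(d)\leq\log d-(k-1)+O((\Delta/d)^{1/k})$.
\end{Lemma}

\begin{proof}
We may assume that $G$ has a perfect matching. Choose one, $M$, with probability proportional to its weight. Then $\log\PM_w(G)=H(M)+\E\sum_{e\in M}\log w(e)$, where $H$ denotes entropy. Give the vertices independent uniform times $\tau_x\in[0,1]$, visit them in decreasing order of time, and at each vertex reveal the edge of $M$ containing it. Let $Q_x$ be the total weight of the edges through $x$ that avoid all edges revealed before $x$ is visited. A random element $X$ of a set of total weight $Q$ satisfies $H(X)+\E\log w(X)\leq\log Q$. So the chain rule gives
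\[\log\PM_w(G)\leq\sum_x\E\bigl[\mathbf{1}\{x\text{ is visited first in its edge of }M\}\log Q_x\bigr].\]

Fix $M$ and $\tau_x=s$. Then $x$ is visited first in its edge with probability $s^{k-1}$. Given this, a split edge through $x$ contributes to $Q_x$ with probability $s^{k(k-1)}$. Hence the conditional mean of $Q_x$ is at most $d_xs^{k(k-1)}+b_x$, where $d_x$ is the weight of all edges through $x$ and $b_x$ is the weight of those that are not split. We have $\avg_xd_x=d$ and $\avg_xb_x\leq\binom k2\Delta$. By Jensen's inequality,
\[\log\PM_w(G)\leq km\int_0^1s^{k-1}\log(ds^{k(k-1)}+k^2\Delta)\,\mathrm{d}s=m\Phi_\Delta(d).\]
The last estimate in the lemma follows from $\log(1+y)\leq ky^{1/k}$ for $y\geq0$.
\end{proof}

For a $(D,\gamma,C)$-regular hypergraph $G$ on $n$ vertices and a set $L$ of vertices, define
\[Z(L)=\PM(G-L)\,D^{-(n-|L|)/k}\,\ee^{(k-1)n/k}.\]
This is a normalized count of the matchings that miss exactly $L$. The second estimate comes from the random greedy process (compare \cite{AK,BB}).

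\begin{Lemma}\label{L:lower}
Every $(D,\gamma,C)$-regular $k$-uniform hypergraph on $n$ vertices has a set $L$ of vertices with $|L|=\os(n)$ and $Z(L)\geq\ee^{-\os(n)}$.
\end{Lemma}

\begin{proof}
Let $\theta=\gamma^c$ for a small constant $c>0$, and let $s=\lfloor(1-\theta)n/k\rfloor$. Repeatedly choose a uniformly random edge among those disjoint from all earlier choices. After $i$ steps, put $p_i=1-ki/n$. For every vertex $x$, covered or not, let $R_x(i)Dp_i^{k-1}$ be the number of edges $e\ni x$ such that no vertex of $e\setminus\{x\}$ is covered. Let $\epsilon_i=\max_x|R_x(i)-1|$, so that $\epsilon_0\leq\gamma$. Stop when $i=s$ or $\epsilon_i>1/2$.

Before we stop, the number of available edges is $(1\pm\epsilon_i)Dp_i^kn/k$. The next edge therefore contains a given uncovered vertex with probability $(1+O(\epsilon_i))k/(np_i)$, and a given pair with probability $O(n^{-2}\theta^{-k})$. Also $(p_{i+1}/p_i)^{k-1}=1-k(k-1)/(np_i)+O((np_i)^{-2})$. Thus, for a constant $K$ depending only on $k$ and $C$, the conditional mean of $R_x(i+1)-R_x(i)$ has absolute value at most
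\[K\Bigl(\frac{\epsilon_i}{np_i}+\frac1{n^2\theta^k}\Bigr).\]
By the codegree bound, $|R_x(i+1)-R_x(i)|=O(n^{-1}\theta^{-k})$. Azuma's inequality and a union bound show that, with probability at least $1/2$, the martingale part of every $R_x$ stays within $n^{-1/3}\theta^{-k}$ of zero. In that event
\[\epsilon_i\leq3\gamma^{1/3}\theta^{-k}+K\sum_{j<i}\frac{\epsilon_j}{np_j}\]
up to and including the stopping time. As $\sum_{j<s}1/(np_j)\leq\log(1/\theta)$, the discrete Gr\"{o}nwall inequality gives $\epsilon_i\leq3\gamma^{1/3}\theta^{-k-K}$. For small $c$ this is $\os(1)$, and the process lasts for $s$ steps.

The probability of a given run is the product of the reciprocals of the numbers of available edges. So the number of matchings of size $s$ is at least
\[\frac1{2\,s!}\prod_{i<s}(1-\os(1))\frac{Dp_i^kn}{k}\geq D^s\ee^{-(k-1)n/k-\os(n)},\]
by Stirling's formula and $\sum_{i<s}\log p_i\geq-n/k$. Each such matching misses $n-ks=\os(n)$ vertices, and there are $\ee^{\os(n)}$ sets of this size. Take $L$ to be the one that occurs most often.
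\end{proof}

\section{Proof of Theorem \ref{T:main}}

Our plan is to start from the set $L$ of Lemma~\ref{L:lower} and remove $k$ vertices from it at a time, losing at most a factor $2$ in $Z(L)$ at each step. The total loss is $\ee^{\os(n)}$, so $G-L$ always has nearly as many perfect matchings as Lemma~\ref{L:upper} allows. This is what makes the next step possible. Lemma~\ref{L:flat} shows that, in such a hypergraph, the edges are used almost uniformly even after we reveal the vertex set of a random half of the matching. Lemma~\ref{L:labelling} converts this into a random, nearly additive labelling that controls the effect of deleting a few vertices. Lemma~\ref{L:step} then carries out the step.

The idea of deducing uniformity from a nearly maximal number of perfect matchings comes from Johansson, Kahn and Vu \cite{JKV}. The construction of the labelling was suggested by the approximation of quantum states by product states in work of Brand\~{a}o and Harrow \cite{BraHar}. No result from either paper is used.

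Call a $(D,\gamma,C)$-regular $k$-uniform hypergraph $G=(V,E)$ on $n=km$ vertices {\em rich} if
\[\PM(G)\geq(D\ee^{1-k})^m\ee^{-\gamma n}.\]
For such a hypergraph, let $M$ be a uniformly random perfect matching. Select each edge of $M$ independently with probability $1/2$, and let $U$ be the union of the selected edges. Then
\begin{equation}\label{E:law}
\Pr(U=S)=\frac{\PM(G[S])\PM(G-S)}{2^m\PM(G)}\qquad(S\subseteq V).
\end{equation}
Put $d=2^{1-k}D$, and for $e\in E$ define the random variable $q_e=\Pr(e\in M\mid U)$. Note that $|E|=(1+\os(1))mD$. For every value of $M$, the codegree bound shows that only an $O(1/n)$ proportion of the edges are not split.

\begin{Lemma}\label{L:flat}
If $G$ is rich, then $\avg_{e}\E(dq_e-1)^+=\os(1)$.
\end{Lemma}

\begin{proof}
Let $G_U$ be the disjoint union of $G[U]$ and $G-U$. Given $U$, the matching $M$ is a uniformly random perfect matching of $G_U$. Given $M$, a split edge belongs to $G_U$ with probability $2^{1-k}$, so the expected number of edges of $G_U$ is $(1+\os(1))md$. Since $H(U)\leq n\log2$, equation \eqref{E:law} gives
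\begin{equation}\label{E:many}
\E\log\PM(G_U)\geq\log\PM(G)+(m-n)\log2\geq m\bigl(\log d-(k-1)-\os(1)\bigr).
\end{equation}

Let $F=\{e:dq_e>1\}$, a set of edges of $G_U$ that is determined by $U$. Put
\[\alpha=\frac{\E|F|}{md},\qquad\alpha'=\frac1m\,\E\sum_{e\in F}q_e.\]
Then $\alpha\leq\alpha'\leq1$ and $\sum_e\E(dq_e-1)^+=md(\alpha'-\alpha)$. For $0<s\leq1$, give weight $1+s$ to the edges in $F$ and weight $1$ to the other edges of $G_U$. By Jensen's inequality,
\[\log\PM_w(G_U)\geq\log\PM(G_U)+\log(1+s)\sum_{e\in F}q_e.\]
On the other hand, Lemma~\ref{L:upper} with $\Delta=2CD/n$ and the concavity of $\Phi_\Delta$ give
\[\E\log\PM_w(G_U)\leq m\Phi_\Delta\bigl((1+s\alpha+\os(1))d\bigr)\leq m\bigl(\log d-(k-1)+s\alpha+\os(1)\bigr).\]
Together with \eqref{E:many}, this shows that $\alpha'\log(1+s)\leq s\alpha+\eta$ for some positive $\eta=\os(1)$ independent of $s$. As $\log(1+s)\geq s-s^2/2$, we get $\alpha'-\alpha\leq s/2+\eta/s$. Now take $s=\sqrt\eta$.
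\end{proof}

\begin{Lemma}\label{L:labelling}
If $G$ is rich, then there are a random labelling $\phi$ and numbers $r_x\geq0$ with $\avg_xr_x=\os(1)$ such that
\begin{itemize}
\item[\textup{(i)}] $\E\avg_e\|\phi(e)\|=\os(1)$; and
\item[\textup{(ii)}] for each fixed $j$, every set $B$ of $jk$ vertices satisfies
\[\frac{D^j\PM(G-B)}{\PM(G)}\geq\E\cos(2\pi\phi(B))-O\Bigl(\sum_{x\in B}r_x\Bigr).\]
\end{itemize}
\end{Lemma}

\begin{proof}
We first construct a probability distribution whose moments compare numbers of matchings. For $S\subseteq V$, let $N(S)=\PM(G[S])d^{-|S|/k}$, and let $W=2^m\PM(G)d^{-m}$. By \eqref{E:law}, $\Pr(U=S)=N(S)N(V\setminus S)/W$. Define
\[K(S,S')=\frac1W\min\{N(S),N(S')\}\,\min\{N(V\setminus S),N(V\setminus S')\}.\]
For a complex vector $z=(z_x)_{x\in V}$, write $z^S=\prod_{x\in S}z_x$. On the torus where $|z_x|=1$ for all $x$, put
\[\mu(z)=\sum_{S,S'}K(S,S')z^S\bar z^{S'}=\frac1W\int_0^\infty\!\!\int_0^\infty\Bigl|\sum_{S:\,N(S)>a,\ N(V\setminus S)>b}z^S\Bigr|^2\mathrm{d}a\,\mathrm{d}b.\]
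This function is nonnegative, and its mean is $\sum_SK(S,S)=1$. Choose $z$ at random with density $\mu$, and put $\xi_x=2z_x$. For disjoint sets $A$ and $B$, orthogonality of monomials gives
\begin{equation}\label{E:moments}
\E\,\xi^A\bar\xi^B=2^{|A|+|B|}\sum_{S\subseteq V\setminus(A\cup B)}K(S\cup A,S\cup B).
\end{equation}
In particular these moments are real and nonnegative.

We draw three conclusions from \eqref{E:moments}. First, $K(S,S\cup B)\leq N(S)N(V\setminus(B\cup S))/W$. If $|B|=jk$, then the sum of the numerators over $S\subseteq V\setminus B$ is $2^{m-j}\PM(G-B)d^{j-m}$. Therefore
\begin{equation}\label{E:count}
\E\,\xi^B\leq\frac{D^j\PM(G-B)}{\PM(G)}.
\end{equation}
Second, $K(S\cup A,S\cup B)\leq\Pr(U=S\cup A)$. Given $M$, the vertices of a split set lie in $U$ independently, so
\begin{equation}\label{E:second}
\E\,\xi^A\bar\xi^B\leq2^{|A|+|B|}\Pr(A\subseteq U,\ B\cap U=\emptyset)\leq1+2^{|A|+|B|}\Pr(A\cup B\text{ is not split}).
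\end{equation}
Third, let $e$ be an edge, let $S\subseteq V\setminus e$ and let $S'=V\setminus(e\cup S)$. Then
\[WK(S,S\cup e)\geq N(S)N(S')-\bigl(N(S)-N(S\cup e)\bigr)^+N(S')-N(S)\bigl(N(S')-N(S'\cup e)\bigr)^+.\]
On the event $U=S\cup e$ we have $dq_e=N(S)/N(S\cup e)$, and on the event $U=S$ we have $dq_e=N(S')/N(S'\cup e)$. If either event has probability zero, then the corresponding subtracted term is zero, because adding $e$ extends a perfect matching of $G[S]$ or $G[S']$. Summing over $S$, we obtain
\[\E\,\xi^e\geq D\Pr(e\in M)-2^k\,\E(dq_e-1)^+.\]
Since $\sum_e\Pr(e\in M)=m$, Lemma~\ref{L:flat} now gives
\begin{equation}\label{E:edges}
\avg_e\E\,\xi^e\geq1-\os(1).
\end{equation}

Next we show that, in these moments, the variables $\xi_x$ of modulus $2$ can be replaced by variables of modulus at most $1$. Define
\[f_x=\E\bigl[\xi_x\mid z_y,\ y\neq x\bigr],\qquad Y_x=\frac1{\deg(x)}\sum_{e\ni x}\xi^{e\setminus\{x\}}.\]
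As a function of $z_x$ alone, $\mu$ has the form $a+bz_x+\bar b\bar z_x$. It is nonnegative, so $a\geq2|b|$. Hence $f_x=2\bar b/a$ satisfies $|f_x|\leq1$ almost surely.

Choose a uniformly random vertex $x$ and two independent uniformly random edges $e,e'$ through it. For any value of $M$, both edges are split with probability $1-O(1/n)$. Given $x$ and $e$, the codebound on pairs shows that $e'\setminus\{x\}$ meets an edge of $M$ that meets $e$ with probability $O(1/n)$. So, with probability $1-O(1/n)$, the sets $e\setminus\{x\}$ and $e'\setminus\{x\}$ are disjoint and their union is split. Expanding $|Y_x|^2$ and using \eqref{E:second}, we find that $\avg_x\E|Y_x|^2\leq1+O(1/n)$.

As $Y_x$ does not depend on $z_x$, we have $\E f_xY_x=\E\,\xi_xY_x=\avg_{e\ni x}\E\,\xi^e$. It follows from \eqref{E:edges} that
\[\avg_x\E|f_x-\overline{Y_x}|^2=\avg_x\bigl(\E|f_x|^2+\E|Y_x|^2-2\,\E f_xY_x\bigr)=\os(1).\]
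Thus the numbers $r'_x=\E|f_x-\overline{Y_x}|+1/n$ have average $\os(1)$.

We claim that every set $B$ of bounded size satisfies
\begin{equation}\label{E:factor}
|\E\,\xi^B-\E f^B|=O\Bigl(\sum_{x\in B}r'_x\Bigr).
\end{equation}
For $x\in B$, obtain $Y'_x$ from $Y_x$ by omitting from the sum the edges that meet $B\setminus\{x\}$. Then $Y'_x$ is bounded, depends only on coordinates outside $B$, and differs from $Y_x$ by $O(1/n)$. In $\E\,\xi^B$, replace the factors $\xi_x$ by $\overline{Y'_x}$ one at a time. When we treat $x$, all other factors are bounded and do not involve $z_x$. So $\xi_x$ can be replaced by $f_x$ without changing the expectation, and then by $\overline{Y'_x}$ with error $O(r'_x)$. Once all factors have been treated, replace each $\overline{Y'_x}$ by $f_x$, again with error $O(r'_x)$. This proves \eqref{E:factor}.

By \eqref{E:edges} and \eqref{E:factor}, $\avg_e\operatorname{Re}\E f^e\geq1-\os(1)$. Since $|f^e|\leq|f_x|$ for each $x\in e$, we have $\avg_x\E(1-|f_x|)=\os(1)$. Define $\phi$ by $f_x=|f_x|\ee^{2\pi\mathrm{i}\phi(x)}$, taking $\phi(x)=0$ if $f_x=0$, and let $r_x=r'_x+\E(1-|f_x|)$. Then, for $B$ of bounded size,
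\[\bigl|\E\,\xi^B-\E\cos(2\pi\phi(B))\bigr|=O\Bigl(\sum_{x\in B}r_x\Bigr).\]
With \eqref{E:count} this gives (ii). With \eqref{E:edges} it gives $\E\avg_e(1-\cos(2\pi\phi(e)))=\os(1)$. Part (i) follows from the Cauchy--Schwarz inequality, as $1-\cos(2\pi y)\geq8\|y\|^2$.
\end{proof}

The next lemma covers some vertices $T$ of $L$ at the price of uncovering a list $A$ of other vertices. For Theorem~\ref{T:main} this list is empty; the general form is needed for Theorem~\ref{T:bounded}. Call a random vertex {\em diffuse} if it takes each value with probability $O(1/n)$.

\begin{Lemma}\label{L:step}
Let $G$ be a $(D,\gamma,C)$-regular $k$-uniform hypergraph on $n$ vertices, and suppose that $|L|=\os(n)$ and $Z(L)\geq\ee^{-\os(n)}$. Then $G$ has a random labelling $\phi$ with $\E\avg_e\|\phi(e)\|=\os(1)$ for which the following holds.

Let $T\subseteq L$ have fixed size, and choose independent uniformly random edges $e_x\ni x$ for $x\in T$. Let $A$ be a random list of $a$ diffuse vertices, possibly depending on these edges, where $a$ is fixed and $a\equiv|T|\pmod k$. Suppose that these choices are independent of $\phi$, and that with probability $1-\os(1)$ the entries of $A$ are distinct and avoid all the sets $e_x\setminus\{x\}$. If
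\begin{equation}\label{E:hyp}
\E\Bigl\|\phi(A)+\sum_{x\in T}\phi(e_x\setminus\{x\})\Bigr\|\leq\frac1{14},
\end{equation}
then there is a set $L'$ with $|L'|=|L|-|T|+a$ and $Z(L')\geq Z(L)/(2n^a)$.
\end{Lemma}

\begin{proof}
Deleting $L$ lowers each degree by at most $|L|CD/n=\os(D)$. So $G-L$ is rich, with some $\gamma'=\os(1)$ in place of $\gamma$. Apply Lemma~\ref{L:labelling} to $G-L$, and extend $\phi$ by zero on $L$. Only an $\os(1)$ proportion of the edges meet $L$, so $\E\avg_e\|\phi(e)\|=\os(1)$ in $G$.

Let $B$ be the list made up of $A$ and the sets $e_x\setminus\{x\}$. Its length is a multiple of $k$, and its entries are diffuse by the codegree bound. Call $B$ {\em valid} if its entries are distinct and lie outside $L$. This has probability $1-\os(1)$. For valid $B$, the left side of Lemma~\ref{L:labelling}(ii), applied to $G-L$, is $Z(L\cup B)/Z(L)$. The error term there has expectation $\os(1)$ because the entries are diffuse. Using \eqref{E:hyp} and $\cos(2\pi y)\geq1-2\pi\|y\|$, we get
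\[\E\bigl[\mathbf{1}\{B\text{ valid}\}Z(L\cup B)\bigr]\geq\Bigl(1-\frac\pi7-\os(1)\Bigr)Z(L)\geq0.55\,Z(L).\]

Some value $A_0$ of $A$ contributes at least an $n^{-a}$ proportion of this expectation. Each choice of $(e_x)_{x\in T}$ has probability $(1+\os(1))D^{-|T|}$. Hence
\[D^{-|T|}\sum Z(L\cup B)\geq\frac{Z(L)}{2n^a},\]
where the sum is over the choices of $(e_x)_{x\in T}$ that form a valid list $B$ with $A_0$. Let $L'=(L\setminus T)\cup A_0$. Adding the edges $e_x$ to a perfect matching of $G-(L\cup B)$ gives a perfect matching of $G-L'$. None arises twice, since $e_x$ is the edge covering $x$. As $|L\cup B|=|L'|+k|T|$, the left side of the last inequality is at most $Z(L')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Let $L_0$ be given by Lemma~\ref{L:lower}. Among all sets $L$ with $|L|\leq|L_0|$ and $Z(L)\geq2^{|L|-|L_0|}Z(L_0)$, choose one of smallest size. Then $|L|=\os(n)$ and $Z(L)\geq\ee^{-\os(n)}$, with constants depending only on $k$ and $C$. If $L$ is empty, then (i) holds for small enough $c$. So suppose that $L$ is not empty and that (ii) fails.

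The partition is balanced and $G-L$ has a perfect matching. Hence $L$ contains a $k$-set $T$ with the same number of vertices in each part as an edge. Take $\phi$ and $(e_x)_{x\in T}$ as in Lemma~\ref{L:step}, with $A$ empty. If $c$ is small enough, Markov's inequality shows that $\phi$ is $\gamma^c$-additive with probability $1-\os(1)$. Fix such a value of $\phi$ and put $\beta=1/(30kC)$. Since (ii) fails, $\phi=\phi_0+\psi$, where $\phi_0$ is constant on each part and $\avg_x\|\psi(x)\|<\beta$.

The sum $\phi_0(e)$ equals $\alpha=\phi_0(T)$ for every edge $e$. Averaging over the edges gives $\|\alpha\|\leq k\beta+\os(1)$. Moreover,
\[\sum_{x\in T}\phi(e_x\setminus\{x\})=(k-1)\alpha+\sum_{x\in T}\psi(e_x\setminus\{x\}),\]
and the codegree bound gives $\E\|\psi(e_x\setminus\{x\})\|\leq C\beta+\os(1)$ for each $x\in T$. Now average over $\phi$. The left side of \eqref{E:hyp} is at most
\[k(k-1)\beta+kC\beta+\os(1)\leq\frac1{15}+\os(1).\]
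Lemma~\ref{L:step} therefore gives a set $L'$ with $|L'|=|L|-k$ and $Z(L')\geq Z(L)/2$, contrary to the choice of $L$.
\end{proof}

\section{Proof of Theorem \ref{T:cyclic}}

Let $B_1,\ldots,B_m$ be the base blocks of a $(v,k,k-1)$-CDF, so that $v=km+1$. We let them act on functions $\psi$ from $\Z_v$ to $\R$ or $\R/\Z$ by
\[B_i\psi(x)=\sum_{b\in B_i}\psi(x+b).\]
These operators commute. This allows us to turn an approximate solution of the equations $B_i\psi=0$ into an exact one. The first half of the argument is a self-correction in the style of Blum, Luby and Rubinfeld \cite{BLR}.

\begin{Lemma}\label{L:correct}
Let $\delta>0$ be small and $v$ large in terms of $k$, and let $I\subseteq\{1,\ldots,m\}$ have size at least $(1-\delta)m$. Suppose that $\psi:\Z_v\to\R/\Z$ satisfies $\avg_x\|B_i\psi(x)\|\leq2\delta$ for all $i\in I$. Then there is $\theta:\Z_v\to\R/\Z$ with $B_i\theta=0$ for all $i\in I$ and $\avg_x\|\psi(x)-\theta(x)\|=O(\delta)$.
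\end{Lemma}

\begin{proof}
Choose $(i,a)$ uniformly among the pairs with $i\in I$ and $a\in B_i$, and put
\[\sigma_{i,a}(x)=\psi(x)-B_i\psi(x-a)=-\sum_{b\in B_i\setminus\{a\}}\psi(x+b-a).\]
Each nonzero difference occurs $k-1$ times in the family. So, for all $j\in I$ and $y\in\Z_v$,
\begin{equation}\label{E:spread}
\E\sum_{b\in B_i\setminus\{a\}}\|B_j\psi(y+b-a)\|\leq\frac{k-1}{k|I|}\sum_x\|B_j\psi(x)\|=O(\delta).
\end{equation}
Let $(j,a')$ be an independent copy of $(i,a)$. Evaluating $B_iB_j\psi=B_jB_i\psi$ at $x-a-a'$ gives
\[\sigma_{i,a}(x)-\sigma_{j,a'}(x)=\sum_{b'\in B_j\setminus\{a'\}}B_i\psi(x-a+b'-a')-\sum_{b\in B_i\setminus\{a\}}B_j\psi(x-a'+b-a).\]
By \eqref{E:spread}, $\E\|\sigma_{i,a}(x)-\sigma_{j,a'}(x)\|=O(\delta)$ for every $x$. So for every $x$ we can choose $\psi'(x)$ with $\E\|\sigma_{i,a}(x)-\psi'(x)\|=O(\delta)$. The first expression for $\sigma_{i,a}$ shows that $\avg_x\|\psi(x)-\psi'(x)\|=O(\delta)$. The second, together with \eqref{E:spread}, shows that for all $j\in I$ and all $y$,
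\[\|B_j\psi'(y)\|\leq\E\|B_j\sigma_{i,a}(y)\|+O(\delta)=O(\delta).\]

Let $u_j:\Z_v\to\R$ be the lift of $B_j\psi'$ whose values are all $O(\delta)$. For $i,j\in I$, the values of $B_iu_j-B_ju_i$ are integers of size $O(\delta)$, and hence $B_iu_j=B_ju_i$. Consider the real matrix $P=\sum_{i\in I}B_i^{\mathsf T}B_i$. The corresponding sum over all base blocks is $(v-k)\mathrm{Id}+(k-1)J$, where $J$ is the all-ones matrix, and each summand has operator norm $k^2$. So the least eigenvalue of $P$ is at least $v-k-k^2\delta m\geq v/2$. Put
\[h=P^{-1}\sum_{i\in I}B_i^{\mathsf T}u_i.\]
Then $\avg_xh(x)^2=O(\delta^2)$. All these matrices are circulant and so commute. Thus $B_jh=P^{-1}\sum_{i\in I}B_i^{\mathsf T}B_iu_j=u_j$ for each $j\in I$, and we can take $\theta=\psi'-h$ modulo $1$.
\end{proof}

\begin{Lemma}\label{L:root}
Let $I$ be nonempty. If a nonconstant $\theta:\Z_v\to\R/\Z$ satisfies $B_i\theta=0$ for all $i\in I$, then the blocks $B_i$ with $i\in I$ vanish at a common $v$th root of unity $\omega\neq1$ in a finite field.
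\end{Lemma}

\begin{proof}
The ring $\Z[X]/(X^v-1)$ acts on functions $\Z_v\to\R/\Z$, with $X$ acting as translation by $1$. The annihilator of the nonzero function $(X-1)\theta$ is a proper ideal. It contains $1+X+\cdots+X^{v-1}$ and $\sum_{b\in B_i}X^b$ for each $i\in I$. Take a maximal ideal containing it. The quotient is a field that is finitely generated as an abelian group, and so it is finite. The image $\omega$ of $X$ satisfies $\omega^v=1$, and each $B_i$ with $i\in I$ vanishes at $\omega$. If $\omega=1$, then $v$ and $k$ are both zero in this field, contrary to $v=km+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:cyclic}]
Form a $(k+1)$-uniform hypergraph $G$ with parts $\Z_v\setminus\{0\}$ and $\{w_1,\ldots,w_m\}$. Its edges are the sets $(B_i+x)\cup\{w_i\}$ with $0\notin B_i+x$. It has $n=(k+1)m$ vertices, all degrees equal $v-k$, and all codegrees are at most $k$. So for large $v$ it is $(v-k,1/n,2k)$-regular, and the partition is balanced. A perfect matching of $G$ gives (i). We may therefore assume that $G$ has a labelling $\phi$ as in Theorem~\ref{T:main}(ii).

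Set $\phi(0)=0$. For a suitable $c>0$ and $\delta=v^{-c}$, we have $\avg_{i,x}\|\phi(w_i)+B_i\phi(x)\|\leq\delta^2$. Let $I$ be the set of indices $i$ for which the average over $x$ is at most $\delta$. Then $|I|\geq(1-\delta)m$. Suppose that (ii) of Theorem~\ref{T:cyclic} fails. By Lemma~\ref{L:root}, every solution of the equations $B_i\theta=0$, $i\in I$, is constant. Its value then lies in $\frac1k\Z/\Z$.

For $y\in\Z_v$, apply Lemma~\ref{L:correct} to $\psi_y(x)=\phi(x+y)-\phi(x)$. We obtain $a_y\in\frac1k\Z/\Z$ with $\avg_x\|\psi_y(x)-a_y\|=O(\delta)$. The identity $\psi_{y+y'}(x)=\psi_y(x+y')+\psi_{y'}(x)$ gives $\|a_{y+y'}-a_y-a_{y'}\|=O(\delta)$, which is less than $1/k$. So $y\mapsto a_y$ is a homomorphism, and it is zero because $\gcd(v,k)=1$.

It follows that $\avg_{x,y}\|\phi(x+y)-\phi(x)\|=O(\delta)$. Hence $\avg_{x\in\Z_v}\|\phi(x)-a\|=O(\delta)$ for some $a\in\R/\Z$, and then $\avg_i\|\phi(w_i)+ka\|=O(\delta)$. Thus $\phi$ is at average distance $O(\delta)$ from a labelling that is constant on each part, a contradiction.
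\end{proof}

\section{Proofs of Theorems \ref{T:random} and \ref{T:bounded}}

For Theorem~\ref{T:random} we use Keevash's count of Steiner systems.

\begin{Lemma}\textup{\cite{Kee}}\label{L:keevash}
Fix $k>t\geq2$, and put $Q=\binom kt$ and $b=\binom vt/Q$. As $v\to\infty$ through integers such that $\binom{k-i}{t-i}$ divides $\binom{v-i}{t-i}$ for $0\leq i<t$, the number of Steiner systems $S(t,k,v)$ on a given point set is $\bigl((1+o(1))\ee^{1-Q}\binom{v-t}{k-t}\bigr)^{b}$.
\end{Lemma}

\begin{proof}[Proof of Theorem \ref{T:random}]
Let $\beta=1/(40k^2)$ and $q=40k/\beta$. An $S(t,k,v)$ is in particular a $2$-design. Call it {\em exceptional} if it has a labelling as in Corollary~\ref{C:designs}. For a system that is not exceptional, the proof of that corollary and Theorem~\ref{T:main}(i) give the required lower bound on the number of sets of $\lfloor v/k\rfloor$ disjoint blocks. The upper bound follows from Lemma~\ref{L:upper}, summed over the $O(v^k)$ possible sets of uncovered points. It remains to show that few systems are exceptional.

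Round the labelling of an exceptional system to multiples of $1/q$. For large $v$, this gives a $(\beta/20)$-additive labelling $\phi$ with $\avg_x\|\phi(x)-a\|\geq3\beta/4$ for all $a$. There are at most $q^v$ possibilities for $\phi$; fix one. By conditioning on $k-1$ of the points of a random $k$-set $B$, we see that the average of $\|\phi(B)\|$ over all $k$-sets is at least $\beta/2$.

Steiner systems are the perfect matchings of a $Q$-uniform hypergraph whose vertices are the $t$-sets of points, and in which each $k$-set $B$ gives the edge consisting of its $t$-subsets. Its degree is $D=\binom{v-t}{k-t}$ and its codegrees are $O(D/v)$. Give $B$ the weight $1-\|\phi(B)\|$, which is at least $\ee^{-2\|\phi(B)\|}$. By Lemma~\ref{L:upper}, the total weight of all systems is at most
\[\bigl((1+o(1))(1-\beta/2)D\ee^{1-Q}\bigr)^b.\]
A system for which $\phi$ is $(\beta/20)$-additive has weight at least $\ee^{-\beta b/10}$. By Lemma~\ref{L:keevash}, such systems form a proportion at most $\ee^{-\beta b/3}$ of all systems. Since $b=\Theta(v^t)$ and $t\geq2$, we have $q^v\ee^{-\beta b/3}=\exp(-\Omega(v^t))$.
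\end{proof}

For Theorem~\ref{T:bounded} we assume nothing about the additive labellings. We use instead that any $t$ points extend to a block, so that their sum can be exchanged for minus the sum of $k-t<t$ points.

\begin{proof}[Proof of Theorem \ref{T:bounded}]
We may assume that $n=v$ is large. Let $G=(V,E)$ be the design, which is $(D,1/n,k)$-regular when $D$ is the number of blocks through a point. As $k-t<t$, we can fix an odd $j$ such that
\[a=(k-1)^3(k-t)^j<t^j.\]
Note that $a\equiv t^j\pmod k$. Let $L_0$ be given by Lemma~\ref{L:lower}, and choose a smallest set $L$ with $|L|\leq|L_0|$ and $Z(L)\geq(2n^a)^{|L|-|L_0|}Z(L_0)$. Since $\gamma=1/n$, we have $|L_0|\log n=\os(n)$, and so $Z(L)\geq\ee^{-\os(n)}$. In particular $G-L$ has a perfect matching. It suffices to show that $|L|<t^j$.

Suppose not. Choose $T\subseteq L$ of size $t^j$, and take $\phi$ and $(e_x)_{x\in T}$ as in Lemma~\ref{L:step}. All further choices are independent of $\phi$. Call a random block {\em diffuse} if it takes each value with probability $O(1/|E|)$. The points of a diffuse block $e$ are diffuse, and $\E\|\phi(e)\|=\os(1)$.

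Begin with the $t^j$ independent lists $e_x\setminus\{x\}$, ordered by a fixed ordering of $V$. Their entries are diffuse. Perform the following operation $j$ times. Divide the current lists into groups of $t$ in a fixed way. For each group and each position, consider the $t$ entries in that position. They are independent and diffuse, and hence distinct with probability $1-O(1/n)$. If they are distinct, choose a uniformly random block containing them and record its other $k-t$ points. Otherwise, record $k-t$ points of a uniformly random block. The chosen block is diffuse, because $|E|=\Theta(\lambda n^t)$. The points recorded for one group form a new list. The new lists are again independent and have diffuse entries.

After these $j$ rounds there is one list, of length $(k-1)(k-t)^j$. Perform two more rounds. In each, replace every entry $y$ by the other $k-1$ points of an independently chosen, uniformly random block through $y$. These blocks are also diffuse. The result is a list $A$ of $a$ diffuse vertices. By the codegree bound applied in the last round, with probability $1-O(1/n)$ its entries are distinct and avoid the sets $e_x\setminus\{x\}$.

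In each round, with probability $1-O(1/n)$, the old and new entries together make up the chosen blocks. So the sum of $\phi$ over all entries changes sign, up to an error of expected norm $\os(1)$. The number $j+2$ of rounds is odd, and therefore
\[\E\Bigl\|\phi(A)+\sum_{x\in T}\phi(e_x\setminus\{x\})\Bigr\|=\os(1).\]
Lemma~\ref{L:step} gives a set $L'$ with $|L'|<|L|$ and $Z(L')\geq Z(L)/(2n^a)$, contrary to the choice of $L$.
\end{proof}

\section{Concluding remarks}

For large $v$, Lemma~\ref{L:obstruction} and Theorem~\ref{T:cyclic} decide whether a $(v,k,k-1)$-CDF can be made disjoint except in one situation: no root of unity $\omega\neq1$ is a zero of every base block, but some such root is a zero of all but $v^{1-c}$ of them. We have not classified these families. In them, the translates of the few nonvanishing blocks must be chosen so that their values at $\omega$ add up to $-\omega^x$, where $x$ is the unused point. In the same way, Theorem~\ref{T:main} makes no claim about hypergraphs satisfying (ii), and many of these do have perfect matchings.

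The codegree bound $O(D/n)$ is most important in Lemma~\ref{L:step}, where it ensures that a random edge through a given uncovered vertex avoids any small exceptional set. It would be interesting to know what expansion condition can replace it in sparser hypergraphs.

Finally, our proof compares numbers of matchings and never modifies an individual matching by a small switch. As a result it gives no efficient algorithm. We do not know whether a parallel class in a random $S(2,5,v)$ with $5\mid v$ can be found in polynomial time.

\end{document}
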